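\documentclass[10pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools}
\usepackage{parskip}
\usepackage[margin=3.3cm]{geometry}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{point}[definition]{}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
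\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\section*{Hilbert's fifth problem for primitive groups of diffeomorphisms}
\end{center}

\begin{abstract}
\noindent
Let $M$ be a compact connected smooth manifold without boundary. We show that every closed subgroup of $\Diff^\infty(M)$ which acts transitively and preserves no foliation is a submanifold and a regular Lie group. The subgroup is not assumed to be locally compact, nor to contain a flow or an arc. For arbitrary closed transitive subgroups, we characterize the Lie subgroups by a H\"older condition on the orbit map. On a non-compact manifold, a closed primitive group can be totally disconnected.
\end{abstract}

\section{Introduction and statement of results}

The diffeomorphisms of a compact manifold $M$ form a regular Lie group $\Diff^\infty(M)$ (see \cite{Milnor,GN}). Which of its subgroups are Lie subgroups is an instance of a basic open problem of infinite-dimensional Lie theory (cf.\ \cite[Section 7]{G06}). Positive answers are known for locally compact groups \cite{BM,MZ}, and for the groups preserving a volume form, a symplectic form or a contact structure \cite{EM,Omori}. Recently, Gl\"ockner \cite{G} and Jakob \cite{Jakob} obtained submanifold charts for the diffeomorphism groups of polytopes and of locally polyhedral manifolds. In these infinite-dimensional cases, the Lie algebra is known in advance and the chart comes from the structure which the group preserves.

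Cartan's closed subgroup theorem fails in $\Diff^\infty(M)$. For example, the smooth maps $(x,y)\mapsto(x,y+\sum_{j\geq1}2^{-j}n_j\cos jx)$ with $n_j\in\Z$ form a closed, totally disconnected, non-discrete group of diffeomorphisms of the torus. This group is not transitive. For transitive groups, one can ask Hilbert's fifth problem without local compactness: do the Lie algebra and the charts exist automatically? We prove that they do for all primitive groups.

Unless the contrary is stated, $M$ is a compact connected $C^\infty$-manifold without boundary, of dimension $n\geq1$. We write $\V$ for its space of smooth vector fields and $\Fl^v_t$ for the flow of $v\in\V$.

\begin{definition}
Let $H\subseteq\Diff^\infty(M)$ be a subgroup which is closed in the $C^\infty$-topology. We put
\[\fh\coloneqq\{v\in\V\colon \Fl^v_t\in H\text{ for all }t\in\R\}.\]
We call $H$ \emph{primitive} if it acts transitively on $M$ and preserves no smooth foliation with leaves of dimension strictly between $0$ and $n$.
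\end{definition}

Our main result reads as follows.

\begin{theorem}\label{main}
Every closed primitive subgroup $H\subseteq\Diff^\infty(M)$ is a submanifold of $\Diff^\infty(M)$ modeled on $\fh$, and a regular Lie group in the sense of \emph{\cite{Milnor}}. The vector fields in $\fh$ span each tangent space of $M$.
\end{theorem}

The Lie group topology is thus the induced topology. In particular, $H$ is locally contractible. Even-dimensional spheres and closed surfaces of non-zero Euler characteristic carry no foliations, so on these manifolds \emph{every} closed transitive group of diffeomorphisms is a Lie group.

Theorem \ref{main} is deduced from a criterion which applies to all transitive groups. Fix a Riemannian metric on $M$, with distance $d$, and a point $x_0\in M$. For a diffeomorphism $g$ near $\id$, let $\hat g\in\V$ be given by $\hat g(x)\coloneqq\exp_x^{-1}(g(x))$. Let $|\cdot|_k$ be the $C^k$-norm on $\V$.

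\begin{definition}
We say that $H$ \emph{has small frames} if, for all $k\in\N$ and $\theta>0$ and all sufficiently small $\eps>0$, there are $g_1,\ldots,g_n\in H$ such that
\[|\hat g_i|_k\leq\eps^{1-\theta}\quad\text{for all }i\qquad\text{and}\qquad|\det(\hat g_1(x_0),\ldots,\hat g_n(x_0))|\geq\eps^{n+\theta}.\]
\end{definition}

\begin{theorem}\label{crit}
For a closed transitive subgroup $H\subseteq\Diff^\infty(M)$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $H$ is a submanifold of $\Diff^\infty(M)$.
\item[(b)] The vector fields in $\fh$ span each tangent space of $M$.
\item[(c)] For all $k\in\N$ and $\alpha<1$, and all sufficiently close $x,y\in M$, there is $g\in H$ with $g(x)=y$ and $|\hat g|_k\leq d(x,y)^\alpha$.
\item[(d)] $H$ has small frames.
\end{itemize}
In this case, $\fh$ is complemented in $\V$ and $H$ is a regular Lie group modeled on $\fh$.
\end{theorem}

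We do not know whether these conditions hold for every closed transitive subgroup; for groups with an invariant foliation, only the equivalence is proved here. Compactness of $M$ cannot be omitted:

\begin{theorem}\label{counter}
The group $\Diff^\infty(\R^4\setminus\{0\})$, with the compact-open $C^\infty$-topology, has a closed totally disconnected subgroup which is $p$-transitive for every $p\in\N$, and hence primitive.
\end{theorem}

The main difficulty is to show that $\fh\neq\{0\}$. This is done in two steps.

\begin{proposition}\label{frames}
Every closed primitive subgroup of $\Diff^\infty(M)$ has small frames.
\end{proposition}

\begin{proposition}\label{approx}
Let $H$ be closed and transitive, with small frames. Then there are $l\in\N$ and $c,\delta_1>0$ with the following property: if $g\in H$ and $|\hat g|_l\leq\delta\leq\delta_1$, then $|\hat g-w|_0\leq\delta^{1+c}$ for some $w\in\fh$.
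\end{proposition}

To prove Proposition \ref{approx}, we extract approximate roots of $g$ from products of conjugates of $g$. The obstruction is a linear functional which is nearly integer-valued on the conjugates of $\hat g$. We show that such a functional nearly vanishes on $\hat g$, using smoothing operators obtained by averaging over $H$.

Several ingredients have a history. Iterated commutators of diffeomorphisms near the identity were studied by Ghys \cite{Ghys}. Nakai \cite{Nakai} and Loray and Rebelo \cite{LR} found local flows in closures of holomorphic pseudogroups, by renormalization at a fixed point. Giblin and Markovic \cite{GM} classified the closed transitive groups of circle homeomorphisms which contain an arc. Lemma \ref{transfer} adapts the Gaussian method of Banaszczyk \cite{Ban,Ban93}, who determined the closed additive subgroups of nuclear Fr\'echet spaces. We also use theorems of Effros \cite{Effros} and of Repov\v{s}, Skopenkov and \v{S}\v{c}epin \cite{RSS}, and the Nash--Moser theorem \cite{Ham}.

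\section{Preliminaries and basic facts}

Throughout Sections 2--6, $H\subseteq\Diff^\infty(M)$ is closed and transitive. We use Bastiani's differential calculus, as in \cite{GN}. For $Z\subseteq H$, let $Z^r$ be the set of products of $r$ elements of $Z$. The push-forward of $w\in\V$ by $g$ is denoted by $g_*w$. The letters $C,C_k,\ldots$ denote constants which may change from line to line.

\begin{point}
Let $\Lambda\coloneqq(1+\nabla^*\nabla)^{1/2}$, acting on vector fields. For $s\in\Z$, let $\cH^s$ be the Sobolev space with norm $\|v\|_s\coloneqq\|\Lambda^sv\|_{L^2}$. Then $\|v\|_k\leq C_k|v|_k$ and $|v|_k\leq C_k\|v\|_{k+n}$. The operator $\Lambda$ has at most $C\lambda^n$ eigenvalues $\leq\lambda$. By \emph{interpolation}, we mean the logarithmic convexity of $s\mapsto\|v\|_s$ and the inequalities $|v|_k\leq C_l|v|_0^{1-k/l}|v|_l^{k/l}$ for $k\leq l$.
\end{point}

\subsubsection*{Estimates for products and conjugates}

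\begin{point}
There is $\eps_*>0$ with the following property. If $\sum_i|\hat g_i|_1\leq\eps_*$ and $g=g_1^{\pm1}\cdots g_N^{\pm1}$, then
\begin{align}
|\hat g|_k&\leq C_k\sum_i|\hat g_i|_k,\label{prod}\\
\Big|\hat g-\sum_i\pm\hat g_i\Big|_k&\leq C_k\Big(\sum_i|\hat g_i|_{k+1}\Big)^2\qquad\text{if }\sum_i|\hat g_i|_{k+1}\leq1,\label{prod2}
\end{align}
with constants independent of $N$. Indeed, $g_i$ is the time-one map of a time-dependent vector field with $C^k$-norms at most $C_k|\hat g_i|_k$. One concatenates these fields and applies Gronwall's lemma, with the tame estimates for composition \cite[II.2]{Ham}.

By Taylor's formula, for each $k$ there is $l$ such that
\begin{equation}\label{comm}
\big|(ghg^{-1}h^{-1})^{\wedge}+[\hat g,\hat h]\big|_k\leq C_k|\hat g|_l|\hat h|_l\big(|\hat g|_l+|\hat h|_l\big)
\end{equation}
for small $|\hat g|_l$ and $|\hat h|_l$. Similarly, if $|\hat g|_{k+2}\leq\eps_*$, then
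\begin{equation}\label{push}
\begin{gathered}
\|g_*w\|_0\leq(1+C|\hat g|_1)\|w\|_0,\qquad\|g_*w-w\|_k\leq C_k|\hat g|_{k+1}\|w\|_{k+1},\\
\|g_*w-w+[\hat g,w]\|_k\leq C_k|\hat g|_{k+2}^2\|w\|_{k+2}.
\end{gathered}
\end{equation}
\end{point}

\begin{lemma}\label{conj}
Let $Z\subseteq H$ be compact. There are constants $b$ and $C_l$ such that the following holds for all $r,l\in\N$ and $h\in Z^r$:
\begin{itemize}
\item[(a)] $|(hgh^{-1})^\wedge-h_*\hat g|_l\leq C_l^r|\hat g|_l^2$, if $C_l^r|\hat g|_l\leq1$.
\item[(b)] $\|h_*w\|_l\leq C_lb^{lr}\|w\|_l$.
\item[(c)] $1+|(hgh^{-1})^\wedge|_l\leq C_lb^{lr}(1+|\hat g|_l)$, if $|\hat g|_1$ and $|(hgh^{-1})^\wedge|_1$ are at most $\eps_*$.
\end{itemize}
\end{lemma}

\begin{proof}
For $z\in Z$, the value of $(zgz^{-1})^\wedge$ at $z(x)$ is a smooth function of $\hat g(x)$ with linear part $T_xz$. This gives (a) for $r=1$, and the general case follows by induction.

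Embed $M$ in a Euclidean space and extend all maps by a tubular retraction. Let $b_0\geq2$ bound the first derivatives of the elements of $Z\cup Z^{-1}$, and let $a_l(r)$ be the supremum of the $l$-th derivatives of all $r$-fold products. If $a_i(r)\leq C_ib_0^{ir}$ for $i<l$, where $l\geq2$, then the chain rule gives $a_l(r+1)\leq b_0a_l(r)+C_lb_0^{lr}$. Hence $a_l(r)\leq C_lb_0^{lr}$ for all $l$. Now (b) and (c) follow from the chain rule, since $\prod_i(1+|\hat g|_{l_i})\leq C_l(1+|\hat g|_l)$ for $\sum_i l_i\leq l$, by interpolation.
\end{proof}

\subsubsection*{The Lie algebra}

\begin{lemma}\label{lie}
\begin{itemize}
\item[(a)] If $g_\nu\in H$, $0<t_\nu\to0$ and $\hat g_\nu/t_\nu\to v$ in $\V$, then $v\in\fh$.
\item[(b)] $\fh$ is a closed $H$-invariant Lie subalgebra of $\V$. A smooth path in $\Diff^\infty(M)$ through $\id$ lies in $H$ if and only if its logarithmic derivative takes values in $\fh$.
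\item[(c)] If $\mathcal K\subseteq\V\setminus\fh$ is compact, there is $k\in\N$ such that $\|\hat g/t-u\|_k\geq1/k$ for all $g\in H$ near $\id$, $t\in\,]0,1/k]$ and $u\in\mathcal K$.
\end{itemize}
\end{lemma}

\begin{proof}
For small $t>0$, the Euler approximations $g_\nu^{\lfloor t/t_\nu\rfloor}$ converge uniformly to $\Fl^v_t$. They are bounded in each $C^k$ by \eqref{prod}, so they converge in $\Diff^\infty(M)$. This proves (a), and (c) follows by compactness. The set $\fh$ is closed and $H$-invariant. It is a vector space by (a), applied to $\Fl^v_t\Fl^w_t$, and differentiating $(\Fl_t^v)_*w$ shows that it is a Lie algebra. The logarithmic derivative of a path in $H$ lies in $\fh$ by (a). Conversely, a path with logarithmic derivative in $\fh$ is a limit of products of flows in $H$.
\end{proof}

\subsubsection*{Consequences of transitivity}

\begin{point}\label{effros}
If a Polish group acts continuously and transitively on a compact metric space, then each orbit map is open \cite{Effros}. This applies to $H$. In particular, $H$ is not discrete. Compact sets lift along continuous open surjections from complete metric spaces. Hence there is a compact set $Z_0\subseteq H$ with $Z_0x_0=M$, and we may assume that $\id\in Z_0=Z_0^{-1}$.
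\end{point}

\begin{lemma}\label{section}
Let $E\to M$ be a fibre bundle associated with a frame bundle of finite order. Then every $H$-invariant section $s$ of $E$ is smooth.
\end{lemma}

\begin{proof}
By \ref{effros}, $s$ is continuous. According to \cite{RSS}, a locally compact subset of a manifold is a $C^1$-submanifold if the ambient local $C^1$-diffeomorphisms which preserve it act transitively on it. Thus $s(M)$ is a $C^1$-submanifold of $E$. Its projection onto $M$ is an equivariant homeomorphism of class $C^1$. It has constant rank and is therefore a $C^1$-diffeomorphism. So $s$ is $C^1$. Now apply the same argument to the jets of $s$.
\end{proof}

\section{Proof of Proposition \ref{frames}}

We associate a Lie algebra with a sequence of small elements of $H$. Primitivity will force it to be transitive. If it is never abelian, commutators produce elements of $H$ at all scales.

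Let $T\coloneqq T_{x_0}M$, let $J$ be the space of $1$-jets of vector fields at $x_0$, and let $H_{x_0}$ be the stabilizer. After adding finitely many elements to $Z_0$, we may assume that $Z_0\cap H_{x_0}$ and $H_{x_0}$ have the same linear span in $\operatorname{End}(J)$. They then have the same span $\mathcal A$ in $\operatorname{End}(T)$.

\begin{point}
Call a sequence $(g_\nu)$ in $H$ \emph{small} if $0<\delta_\nu\coloneqq|\hat g_\nu|_0\to0$ and $|\hat g_\nu|_k\leq\delta_\nu^{1-o(1)}$ for each $k$. Fix such a sequence and a free ultrafilter on $\N$, to which ``almost all'' refers.

A real sequence $(a_\nu)$ is \emph{moderate} if, for every $\theta>0$, we have $|a_\nu|\leq\delta_\nu^{-\theta}$ for almost all $\nu$. It is \emph{negligible} if, for some $\theta>0$, we have $|a_\nu|\leq\delta_\nu^\theta$ for almost all $\nu$. The moderate sequences modulo the negligible ones form a field $\K\supseteq\R$.

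A sequence in $\V$ is moderate, resp.\ negligible, if all its $C^k$-norms are. By interpolation, a moderate sequence with negligible $C^0$-norm is negligible. The quotient is a Lie algebra over $\K$. Let $\fa$ be the subalgebra generated by all sequences
\[\big((z_\nu)_*\hat g_\nu/\delta_\nu\big)_\nu\qquad\text{with } z_\nu\in Z_0^r\text{ for some }r\text{ independent of }\nu.\]
It is invariant under all such sequences $(z_\nu)$.
\end{point}

\begin{lemma}\label{algebra}
Let $H$ be primitive. Then the following holds:
\begin{itemize}
\item[(a)] The values of $\fa$ at $x_0$ fill $T\otimes\K$.
\item[(b)] If $\fa$ is abelian, then $H$ preserves a smooth linear connection on $TM$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $D\subseteq T\otimes\K$ be the space of these values. It is invariant under $\mathcal A\otimes\K$. It is non-zero, because an element of $Z_0$ moves a maximum point of $|\hat g_\nu|$ to $x_0$.

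Let $G\subseteq\operatorname{GL}(T)\cap\mathcal A$ be the closure of the linear isotropy group. For $x\in M$, choose $h\in H$ with $h(x)=x_0$. The coset $G\circ T_xh$ does not depend on $h$, and depends smoothly on $x$ by Lemma \ref{section}. So there is a smooth $T$-valued $1$-form $\omega$ on a closed ball $V$ around $x_0$ with $\omega_x\in G\circ T_xh$ and $\omega_{x_0}=\id_T$.

Let $u\in\fa$ and $x_\nu\in V$. Choose $z_\nu\in Z_0$ with $z_\nu(x_\nu)=x_0$. Then $\omega(u_\nu(x_\nu))=A_\nu\big(((z_\nu)_*u_\nu)(x_0)\big)$ for a bounded sequence $(A_\nu)$ in $G$. Hence this sequence represents an element of $D$. If $\xi\in T^*\otimes\K$ annihilates $D$, it follows that $\sup_V|\xi_\nu(\omega(u_\nu))|$ is negligible. By interpolation, so are the derivatives of these functions. The formula
\[d\omega(u,u')=u.\omega(u')-u'.\omega(u)-\omega([u,u'])\]
now shows that $d\omega_{x_0}(D,D)\subseteq D$.

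By the Gram--Schmidt process, $D$ has a basis represented by a sequence of orthonormal systems in $T$. Their limit along the ultrafilter spans a subspace $D_0\subseteq T$ of the same dimension, with $\mathcal AD_0\subseteq D_0$ and $d\omega_{x_0}(D_0,D_0)\subseteq D_0$. The $H$-translates of $D_0$ form an invariant distribution, which equals $\omega^{-1}(D_0)$ on $V$. It is smooth and involutive at $x_0$, hence everywhere. As $H$ is primitive, $D_0=T$.

(b) If $u\in\fa$ vanishes at $x_0$, then $[u,\fa]=0$ and (a) show that its $1$-jet vanishes there. So the $1$-jets of $\fa$ define an $H_{x_0}$-equivariant splitting of $J\otimes\K\to T\otimes\K$. Equivariant splittings are the solutions of a system of linear equations with real coefficients. Hence there is a real one. Its translates form an invariant splitting of $J^1TM\to TM$, that is, an invariant connection. It is smooth by Lemma \ref{section}.
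\end{proof}

\begin{lemma}\label{cascade}
If $H$ is primitive and preserves no connection, then there is a small sequence with $\delta_\nu^3\leq\delta_{\nu+1}<\delta_\nu$ for all $\nu$.
\end{lemma}

\begin{proof}
We claim that there is an integer $K\geq5$ with the following property. If $g\in H$ satisfies
\begin{equation}\label{K}
0<\delta\coloneqq|\hat g|_0\leq1/K\qquad\text{and}\qquad|\hat g|_K\leq\delta^{1-1/K},
\end{equation}
then, for some $z\in Z_0^K$, the commutator $g'$ of $g$ and $zgz^{-1}$ moves a point by at least $\delta^3$. Otherwise, counterexamples for $K=5,6,\ldots$ form a small sequence. By \eqref{comm} and Lemma \ref{conj}(a), the generators of its algebra $\fa$ commute, contrary to Lemma \ref{algebra}(b).

For small $\delta$, \eqref{prod}, \eqref{prod2} and Lemma \ref{conj} give
\[|\hat g'|_0\leq C|\hat g|_1^2\leq\delta^{3/2}\qquad\text{and}\qquad 1+|\hat g'|_l\leq C_l(1+|\hat g|_l)\quad\text{for all }l.\]
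Choose $g_0\neq\id$ in $H$ close to $\id$, and put $g_{\nu+1}\coloneqq g_\nu'$ as long as \eqref{K} holds. Then $\delta_\nu\leq\delta_0^{(3/2)^\nu}$ and $|\hat g_\nu|_l\leq C_l^\nu(1+|\hat g_0|_l)$. For $l=4K^2$ and $g_0$ close enough to $\id$, the last bound is at most $\delta_\nu^{-1}$. Interpolation gives $|\hat g_\nu|_K\leq C\delta_\nu^{1-1/(2K)}$, so \eqref{K} persists. Interpolation with $l\to\infty$ shows that the sequence is small.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{frames}]
If $H$ preserves a connection, it is a closed subgroup of the group of affine transformations, which is a second countable Lie transformation group \cite[Chapter II, Theorem 1.3]{Kob}. Then $\fh$ spans $T$, and its flows provide small frames.

Otherwise, suppose that the condition for small frames fails for some $k$ and $\theta$ along a sequence $\eps_\nu\to0$. By Lemma \ref{cascade}, there is a small sequence with $\eps_\nu^3\leq\delta_\nu\leq\eps_\nu$. By Lemma \ref{algebra}(a), there are iterated brackets $u_1,\ldots,u_n$ of generators of $\fa$ whose values at $x_0$ are linearly independent over $\K$. Let $p_i\geq1$ be the length of $u_i$. By \eqref{comm}, the corresponding group commutators $f_{i,\nu}\in H$ are such that $\hat f_{i,\nu}/\delta_\nu^{p_i}$ represents $\pm u_i$. Put $N_{i,\nu}\coloneqq\lfloor\eps_\nu/\delta_\nu^{p_i}\rfloor$. By \eqref{prod2}, the fields
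\[\big(f_{i,\nu}^{N_{i,\nu}}\big)^\wedge\big/\big(N_{i,\nu}\delta_\nu^{p_i}\big)\]
also represent $\pm u_i$, and the denominators lie in $[\eps_\nu/2,\eps_\nu]$. Thus these powers satisfy both required inequalities for almost all $\nu$, a contradiction.
\end{proof}

\section{Averaging operators and almost integral functionals}

In this section and the next, $H$ has small frames. We put $\eps_j\coloneqq2^{-2^j}$, so that $\eps_{j+1}=\eps_j^2$.

\begin{lemma}\label{smooth}
There are a compact set $Z\subseteq H$ containing $\id$ and probability measures $\mu_j$ on $Z$, defined for large $j$, such that the operators $S_ju\coloneqq\int y_*u\,d\mu_j(y)$ and the sets $E_j\coloneqq\{e\in Z\colon|\hat e|_0\leq\eps_j^3\}$ have the following properties:
\begin{itemize}
\item[(a)] $S_j\colon\cH^0\to\V$ is continuous, and $S_ju\to u$ in $\V$ for each $u\in\V$.
\item[(b)] $\mu_j$-almost every $y$ is a finite product $e_1\cdots e_r$ of elements of $E_j$ whose partial products $e_1\cdots e_i$ lie in $Z$.
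\item[(c)] For each $k\geq0$, all sufficiently large $j$ and all $e\in E_j$, we have
\[\|(e_*-1)u\|_k\leq\eps_j\|u\|_{k+1}\qquad\text{and}\qquad\|(e_*-1)S_{j+1}u\|_k\leq\eps_j^{1/2}\|u\|_k.\]
\end{itemize}
\end{lemma}

\begin{proof}
We first construct a random walk for each frequency $\lambda=2^i$. Here $o(1)$ refers to $i\to\infty$. Put $\eps\coloneqq\lambda^{-25}$. By a diagonal argument, there are $n$ elements $g\in H$ for which the fields $\hat g/\eps$ have $C^k$-norms at most $\lambda^{o(1)}$ for each $k$, and determinant at least $\lambda^{-o(1)}$ at $x_0$. Such a lower bound persists on a ball of radius $\lambda^{-o(1)}$. Conjugating by elements of $Z_0$, we obtain $g_1,\ldots,g_p\in H$ with $p\leq\lambda^{o(1)}$ such that the fields $v_a\coloneqq\hat g_a/\eps$ satisfy $|v_a|_k\leq\lambda^{o(1)}$ and $\max_a|\xi(v_a)|\geq\lambda^{-o(1)}|\xi|$ for all $\xi\in T^*M$. Consequently,
\begin{equation}\label{ell}
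\|w\|_1\leq\lambda^{o(1)}\Big(\max_a\|[v_a,w]\|_0+\|w\|_0\Big).
\end{equation}
Let $f_a\coloneqq g_a^q$ with $q\coloneqq\lfloor\lambda^{-1.1}/\eps\rfloor$, and put $t\coloneqq q\eps$. By \eqref{prod2} and \eqref{push},
\begin{equation}\label{step}
\|(f_a)_*w-w+t[v_a,w]\|_0\leq t^2\lambda^{o(1)}\|w\|_2.
\end{equation}
One step of the walk is $\id$ with probability $1/2$, and $f_a$ with probability $1/(2p)$. Let $R$ be the corresponding averaging operator, and let $Y_i$ be a product of $\lfloor\lambda^{0.4}\rfloor$ independent steps.

As a word in the $g_a$, the element $Y_i$ has letters whose $C^k$-norms add up to at most $\lambda^{-0.7+o(1)}$. This is summable in $i$. By \eqref{prod}, for large $i_0$ the products $Y_{i'}Y_{i'+1}\cdots$ of independent factors converge for all $i'\geq i_0$. Together with all their subwords, they lie in a compact set $Z\subseteq H$, and they tend uniformly to $\id$ as $i'\to\infty$. Let $S^{(i')}$ be their averaging operators. The operators $z_*$ with $z\in Z$ are uniformly bounded on each $\cH^s$.

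Let $u$ have $\Lambda$-spectrum in $[\lambda,2\lambda]$ and $\|u\|_0=1$. Put $w_r\coloneqq R^rS^{(i+1)}u$ for $0\leq r\leq\lambda^{0.4}$. Then $\|w_r\|_s\leq C_s\lambda^s$ for all $s\in\Z$. Fix $N\in\N$ and suppose that $\|w_r\|_0\geq\lambda^{-N}$. Interpolation with $s\to\pm\infty$ gives
\[\|w_r\|_1\geq\lambda^{1-o(1)}\|w_r\|_0\qquad\text{and}\qquad\|w_r\|_2\leq\lambda^{2+o(1)}\|w_r\|_0.\]
By \eqref{ell} and \eqref{step}, we get $\|(f_a)_*w_r-w_r\|_0\geq\lambda^{-0.1-o(1)}\|w_r\|_0$ for some $a$. Convexity, the parallelogram law and \eqref{push} yield
\[\|w_{r+1}\|_0^2\leq\frac1p\sum_a\Big\|\frac{w_r+(f_a)_*w_r}2\Big\|_0^2\leq\big(1+\lambda^{-1}-\lambda^{-0.2-o(1)}\big)\|w_r\|_0^2.\]
For large $i$, this cannot continue for $\lfloor\lambda^{0.4}\rfloor$ steps. So $\|w_r\|_0<\lambda^{-N}$ for some $r$. Hence $\|S^{(i')}u\|_0\leq C_N\lambda^{-N}$ whenever $i_0\leq i'\leq i$. As $N$ is arbitrary, interpolation gives the same decay in each $\cH^k$. Summing over dyadic spectral intervals, we see that $S^{(i')}$ maps $\cH^0$ continuously to $\V$, and that $\|S^{(i')}u\|_{k+1}\leq C_k2^{i'}\|u\|_k$ for all $u$.

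Let $\mu_j$ be the law of the product with $i'=2^{j-3}$, so that $2^{i'}=\eps_j^{-1/8}$. Then (a) holds. All letters lie in $E_j$, and so does a sufficiently late tail of the product. This gives (b). For $e\in E_j$, interpolation gives $|\hat e|_{k+2}\leq C_k\eps_j^2$. Together with \eqref{push} and $\|S_{j+1}u\|_{k+1}\leq C_k\eps_j^{-1/4}\|u\|_k$, this proves (c).
\end{proof}

We keep $Z$ and $S_j$ from now on. The next lemma rests on the fact that an integer of modulus less than $1$ is zero.

\begin{lemma}\label{kron}
For each $k\geq0$, the following holds for all sufficiently large $j$. Let $m$ be a power of $2$, let $\kappa\leq20^{-m}$, $u\in\V$ and $\chi\in(\cH^k)'$. Suppose that
\[\|\chi\|\,\|u\|_{k+1}\leq\eps_j^{-m/8}\qquad\text{and}\qquad\dist(\chi(h_*u),\Z)\leq\kappa\quad\text{for all }h\in Z^{6m}.\]
Then $|\chi((1-S_j)^mu)|\leq2^m\kappa$.
\end{lemma}

\begin{proof}
For $h\in Z^{6m}$, let $F(h)$ be the integer nearest to $\chi(h_*u)$. Extend $F$ linearly to the span of $Z^{6m}$ in the group ring $\Z[H]$. Let $B\geq1$ bound the operators $z_*$, $z\in Z$, on $\cH^k$ and $\cH^{k+1}$.

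For $0\leq i\leq\log_2m$, put $q\coloneqq m/2^i$. A \emph{monomial of level $i$} is a product of at most $6m-4q$ factors in $\Z[H]$, of which exactly $q$ have the form $e-1$ with $e\in E_{j+i}$, while the others belong to $Z$. We show by downward induction on $i$ that $F(P)=0$ for each such monomial $P$. Note that $\eps_{j+i}^q=\eps_j^m$.

If $q=1$, then $|F(P)|\leq2\kappa+B^{6m}\eps_j^{m-m/8}<1$ by Lemma \ref{smooth}(c). Hence $F(P)=0$.

Let $q>1$, and let $y_1,\ldots,y_q$ be independent with law $\mu_{j+i+1}$. Insert $1=y_a+(1-y_a)$ to the right of the $a$-th factor $e-1$. This gives $P=\sum_IP_I$, where $I\subseteq\{1,\ldots,q\}$ records the places at which $1-y_a$ is chosen. By Lemma \ref{smooth}(b),
\begin{equation}\label{tele}
1-y_a=\sum_\nu e_1\cdots e_{\nu-1}(1-e_\nu)\qquad\text{with }e_\nu\in E_{j+i+1},\quad e_1\cdots e_{\nu-1}\in Z.
\end{equation}
If $|I|\geq q/2$, apply \eqref{tele} at $q/2$ places and multiply out all other differences. At most $2q$ factors are added. So $P_I$ is an integer combination of monomials of level $i+1$, and $F(P_I)=0$.

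If $|I|<q/2$, the expectation of the operator $(P_I)_*$ contains at least $q/2$ factors $(e_*-1)S_{j+i+1}$. Its norm on $\cH^k$ is therefore at most $(1+B)^{8m}\eps_j^{m/4}$. Moreover, $F(P_I)$ differs from $\chi((P_I)_*u)$ by at most $4^m\kappa$. Taking expectations, we obtain
\[|F(P)|\leq8^m\kappa+2^m(1+B)^{8m}\eps_j^{m/8}<1\]
for large $j$. Thus $F(P)=0$.

Finally, let $y_1,\ldots,y_m$ be independent with law $\mu_j$. As in \eqref{tele}, the element $P=(1-y_1)\cdots(1-y_m)$ is an integer combination of monomials of level $0$. Hence $|\chi(P_*u)|\leq2^m\kappa$. It remains to take the expectation.
\end{proof}

We also need a quantitative form of Kronecker's approximation theorem. It is important that the error does not depend on the dimension.

\begin{lemma}\label{transfer}
Let $L$ be a sufficiently large integer and $D\leq L$. Let $a_1,\ldots,a_D>0$ with $\sum a_i^2\leq1$, and write $|x|_a^2\coloneqq\sum a_i^2x_i^2$ for $x\in\R^D$. Let $U=-U$ be a subset of the Euclidean ball of radius $e^L$ with $0\in U$, and let $x\in\R^D$. Suppose that $|\langle\chi,x\rangle|\leq1/10$ for every $\chi\in\R^D$ with
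\begin{equation}\label{good}
|\chi|_a\leq2\qquad\text{and}\qquad\dist(\langle\chi,u\rangle,\Z)\leq1/L\quad\text{for all }u\in U.
\end{equation}
Then there is a sum $y$ of at most $2L^7$ elements of $U$ with $|x-y|_a\leq2$.
\end{lemma}

\begin{proof}
Let $\Omega_N$ be the open $L^{-5}$-neighbourhood of the set of sums of $N$ elements of $U$. We have
\[\vol\Omega_{L^4}/\vol\Omega_0\leq(1+L^9e^L)^L<(1+1/L)^{L^4}.\]
So $\vol\Omega_{N+1}\leq(1+1/L)\vol\Omega_N$ for some $N<L^4$. Let $\nu$ be the uniform probability measure on $\Omega_N$, and let $\varphi(\chi)\coloneqq\int e^{2\pi i\langle\chi,y\rangle}d\nu(y)$, which is real. For $u\in U$, both $\Omega_N$ and $\Omega_N+u$ lie in $\Omega_{N+1}$. Hence $|\varphi(\chi)|\,|1-e^{2\pi i\langle\chi,u\rangle}|\leq2/L$. Thus $|\varphi(\chi)|\geq1/2$ implies the second condition in \eqref{good}.

Let $\mu$ be the $2L^3$-fold convolution power of $\nu$, let $\gamma(y)\coloneqq e^{-\pi|y|^2}$ and $F\coloneqq\mu*\gamma$. Then
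\[F(y)=F(0)\int\cos(2\pi\langle\chi,y\rangle)\,d\rho(\chi),\qquad\text{where }d\rho\coloneqq F(0)^{-1}\varphi^{2L^3}\gamma\,d\chi\]
is a probability measure. As $\mu$ is supported in the ball of radius $e^{2L}$, we have $\varphi^{2L^3}\gamma\geq1/2$ on the cube $[0,e^{-3L}]^D$. So $F(0)\geq\frac12e^{-3L^2}$, and $\rho(|\varphi|<1/2)\leq4^{-L^3}/F(0)\leq1/100$.

Since $\partial_i^2\gamma=(4\pi^2y_i^2-2\pi)\gamma\geq-2\pi\gamma$, we have
\begin{equation}\label{moment}
|\partial_i^2F(x)|\leq4\pi^2F(0)\int\chi_i^2\,d\rho=-\partial_i^2F(0)\leq2\pi F(0).
\end{equation}
Markov's inequality gives $\rho(|\chi|_a>2)\leq1/(8\pi)$. Hence \eqref{good} holds with probability at least $0.95$, and the hypothesis yields $F(x)\geq F(0)/2$. By \eqref{moment},
\[4\pi^2\int(x_i-y_i)^2\gamma(x-y)\,d\mu(y)=\partial_i^2F(x)+2\pi F(x)\leq6\pi F(x).\]
Therefore $|x-y|_a\leq1$ on a set of positive $\mu$-measure. Almost every $y$ lies within $2L^3L^{-5}\leq1$ of a sum of at most $2L^7$ elements of $U$.
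\end{proof}

\section{Proof of Proposition \ref{approx}}

The next lemma replaces an element of $H$ by a much smaller one with almost the same direction. Put $\beta\coloneqq1/(2000n)$.

\begin{lemma}\label{root}
There is $k_0>n$ such that, for each $k\geq k_0$, there are $c,\delta_0>0$, $K\in\N$ and constants $C_l$ with the following property. Let $g\in H$, $0<\delta\leq\delta_0$ and $v\coloneqq\hat g/\delta$, and suppose that
\begin{equation}\label{adm}
\|v\|_1\leq2,\qquad\|v\|_k\leq\delta^{-\beta},\qquad1+|\hat g|_K\leq\delta^{-\beta K}.
\end{equation}
Put $\tau\coloneqq\delta^c$. Then there is $g'\in H$ such that
\begin{align}
\|\hat g'/(\tau\delta)-v\|_k&\leq\tau^{1/2},\label{low}\\
1+|\hat g'|_l&\leq C_l\,\delta\,\tau^{-\beta l/2}(1+|\hat g|_l)\qquad\text{for all }l\geq K.\label{high}
\end{align}
Moreover, $K$ can be chosen increasing in $k$.
\end{lemma}

\begin{proof}
\emph{Step 1: The parameters.} The letter $A$ will stand for finitely many constants which depend only on $Z$. Fix $j$ so large that Lemma \ref{kron} applies to $\cH^0$, and that $\eps\coloneqq\eps_j$ satisfies $A\leq\eps^{-\beta/400}$ for all these constants. Put $S\coloneqq S_j$.

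The image under $S$ of the unit ball of $\cH^0$ has compact closure $\mathcal K_0$ in $\V$. Choose a finite-dimensional subspace $W\subseteq\fh$ such that each element of $\mathcal K_0\cap\fh$ has $\cH^0$-distance less than $\eps$ from $W$. Then
\[\mathcal K\coloneqq\{u\in\mathcal K_0\colon\dist_{\cH^0}(u,W)\geq\eps\}\]
is compact and disjoint from $\fh$. Let $k_0>n$ be as in Lemma \ref{lie}(c) for $\mathcal K$.

Now let $k\geq k_0$ and $s\coloneqq2n+2$. Given $c$ and $\delta$, let $m$ be the power of $2$ with
\[\eps^{m/50}\leq\tau<\eps^{m/100}.\]
Then $A^m\leq\tau^{-\beta/4}$. We choose $c\leq\beta/100$ so small that the factors $C^m$ in Step 2, where $C$ depends only on $k$ and $Z$, are at most $\delta^{-\beta}$. Note that $\eps^{-m}\leq\delta^{-\beta}$. Next we choose $K\geq\max\{8/(c\beta),2(k+s)\}$. All inequalities below are asserted for sufficiently small $\delta$, and this determines $\delta_0$.

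\emph{Step 2: Sums are realized by products.} For $r\in\N$, put
\[U_r\coloneqq\{\pm h_*v\colon h\in Z^r\}\cup\{h_*w\colon h\in Z^r,\ w\in W,\ \|w\|_0\leq1\},\]
and let $U\coloneqq U_{13m}$. By \eqref{adm}, we have $\|v\|_K\leq\delta^{-2\beta K}$. Interpolation gives $\|v\|_{k+s}\leq\delta^{-\beta(1+4s)}$. With Lemma \ref{conj}(b), it follows that
\begin{equation}\label{U}
\|u\|_{k+s}\leq\delta^{-1/100}\qquad\text{and}\qquad\|u\|_K\leq\delta^{-3\beta K}\qquad\text{for all }u\in U.
\end{equation}
For $u=\pm h_*v$, put $g_u\coloneqq hg^{\pm1}h^{-1}$. For $u=h_*w$, put $g_u\coloneqq h\Fl^w_\delta h^{-1}$. These are elements of $H$, and $|\hat g_u-\delta u|_{k+1}\leq\delta^{1.95}$ by Lemma \ref{conj}(a). By \eqref{prod2}, a product $f=g_{u_1}\cdots g_{u_N}$ with $N\leq\delta^{-1/2}$ satisfies
\begin{equation}\label{real}
\|\hat f-\delta(u_1+\cdots+u_N)\|_k\leq N^2\delta^{1.9}.
\end{equation}
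By \eqref{prod} and Lemma \ref{conj}(c), also $1+|\hat f|_l\leq C_l\delta^{-1}\tau^{-\beta l/4}(1+|\hat g|_l)$. Since $\delta^{-2}\leq\tau^{-\beta l/4}$ for $l\geq K$, every such product satisfies \eqref{high}.

\emph{Step 3: Modulo $W$, the operator $S$ contracts $v$.} We construct $w_0,\ldots,w_{m-1}\in W$ with $\|w_i\|_0\leq A$ such that
\begin{equation}\label{contract}
S^mv=v_m+\sum_{i<m}S^{m-1-i}w_i,\qquad\|v_m\|_0\leq A\eps^m.
\end{equation}
Put $v_0\coloneqq v$ and $v_{i+1}\coloneqq Sv_i-w_i$. If $\|v_i\|_0<\eps^m$, take $w_i\coloneqq0$. Otherwise, we claim that $w_i$ can be chosen with $\|v_{i+1}\|_0\leq\eps\|v_i\|_0$. These choices give \eqref{contract}.

If the claim fails, then $u\coloneqq Sv_i/\|v_i\|_0$ lies in $\mathcal K$. Now $u$ is a linear combination of averages over $U$, with coefficients of total modulus at most $Am\eps^{-m}\leq\delta^{-1/100}$. So $\delta^{1/100}u$ is the expectation of a random element of $U$. Take $N\coloneqq\lfloor\delta^{-1/2}\rfloor$ independent samples. By \eqref{U}, the variance of their mean in $\cH^k$ is at most $\delta^{-1/50}/N$. For suitable samples, the product $f$ in \eqref{real} and $t\coloneqq N\delta^{1.01}$ thus satisfy
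\[\|\hat f/t-u\|_k\leq\delta^{-1/50}N^{-1/2}+N\delta^{0.89}.\]
Both $t$ and this bound are less than $1/k_0$, contrary to the choice of $k_0$.

\emph{Step 4: Almost integral functionals are small on $v$.} Let $\chi\in(\cH^{k+2n})'$ satisfy $\|\chi\|\leq C\tau^{-2}$ for a fixed constant $C$, and $\dist(\chi(u),\Z)\leq\tau$ for all $u\in U$.We show that $|\chi(v)|\leq1$. Choose $j'$, independently of $\delta$, so large that Lemma \ref{kron} applies to $\cH^{k+2n}$ and $\eps_{j'}\leq\eps^{1/c}$. For $u\in U_{7m}$, we have $\|\chi\|\,\|u\|_{k+2n+1}\leq\delta^{-1}\leq\eps_{j'}^{-m/8}$. By Lemma \ref{kron}, the functional
\[\chi'\coloneqq\chi\circ\big(1-(1-S_{j'})^m\big)=\chi\circ S_{j'}\sum_{i<m}(1-S_{j'})^i\]
differs from $\chi$ by at most $2^m\tau$ on $U_{7m}$. So its values on $U_{7m}$ lie within $\kappa\coloneqq(1+2^m)\tau$ of $\Z$. Since $S_{j'}$ is smoothing, $\chi'$ has norm at most $\tau^{-3}$ on $\cH^0$.

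For $h\in Z^m$, we have $\tau^{-3}\|h_*v\|_1\leq\tau^{-4}\leq\eps^{-m/8}$. Hence Lemma \ref{kron} applies a second time, now to $\chi'$, $\cH^0$ and $S$. Averaging over $h$, we obtain
\begin{equation}\label{first}
|\chi'((1-S)^mS^iv)|\leq2^m\kappa\qquad\text{for }0\leq i\leq m.
\end{equation}
For $h\in Z^{2m}$, the functional $\chi'\circ h_*$ stays within $\kappa$ of $\Z$ on the unit ball of $W$. As this ball is connected,
\begin{equation}\label{second}
|\chi'(S^iw)|\leq\kappa\|w\|_0\qquad\text{for }w\in W\text{ and }0\leq i\leq2m.
\end{equation}
Expanding $((1-X)+X)^{2m-1}$ gives an identity $1=(1-X)^mp(X)+X^mq(X)$, where $p$ and $q$ have degree less than $m$ and coefficients of total modulus at most $8^m$. Apply it to $S$ and $v$. By \eqref{contract}, \eqref{first} and \eqref{second},
\[|\chi(v)|\leq2^m\tau+|\chi'(v)|\leq A^m(\tau+\tau^{-3}\eps^m)\leq1.\]

\emph{Step 5: Conclusion.} Let $\pi$ be the spectral projection of $\Lambda$ for the eigenvalues $\lambda_i\leq\delta^{-10\beta}$. Its rank $D$ is at most $L\coloneqq\lceil\delta^{-1/100}\rceil$, and $1/L\leq\tau$. By \eqref{U}, we have $\|u-\pi u\|_k\leq\delta^{2\beta K}\leq\delta^2$ for $u\in U$.

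Use an eigenbasis to identify the range of $\pi$, with the norm $\tau^{-2}\|\cdot\|_{k+n}$, with Euclidean $\R^D$. Put $a_i\coloneqq a\lambda_i^{-n}$, where $a^{-2}$ is the convergent sum of $\lambda_i^{-2n}$ over all eigenvalues. Then $|x|_a=a\tau^{-2}\|x\|_k$. Moreover, $|\chi|_a\leq2$ implies that $\chi\circ\pi$ has norm at most $2a^{-1}\tau^{-2}$ on $\cH^{k+2n}$.

By Step 4, Lemma \ref{transfer} applies to $\pi U$ and $x\coloneqq\tau\pi v$. We obtain $u_1,\ldots,u_N\in U$ with $N\leq\delta^{-1/10}$ and
\[\|u_1+\cdots+u_N-\tau v\|_k\leq C\tau^2.\]
By Step 2, the element $g'\coloneqq g_{u_1}\cdots g_{u_N}$ satisfies \eqref{low} and \eqref{high}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{approx}]
First fix $k\geq k_0$ and iterate Lemma \ref{root}, replacing $(g,\delta)$ by $(g',\tau\delta)$. Write $(g^{(i)},\delta^{(i)})$ for the resulting pairs and $v^{(i)}\coloneqq\hat g^{(i)}/\delta^{(i)}$. After shrinking $\delta_0$, the last two conditions in \eqref{adm} are preserved, by \eqref{low} and \eqref{high}. We may also assume that the increments in \eqref{low} add up to at most $2\delta^{c/2}$, where $\delta$ is the initial value. So the iteration continues indefinitely if $\|v\|_1+2\delta^{c/2}\leq2$ at the start.

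Along this iteration, $\|v^{(i)}\|_k$ is bounded. For each $l\geq K$, we have $C_l\delta^{(i)}\leq1$ for large $i$. Hence \eqref{high} gives
\[|\hat g^{(i)}|_l=O\big((\delta^{(i)})^{-\beta l/2}\big),\qquad\text{and so}\qquad\|v^{(i)}\|_{k+1}=O\big((\delta^{(i)})^{-(1+\beta l/2)/(l-k)}\big)\]
by interpolation. Taking $l$ large, we see that \eqref{adm} holds for $k+1$ for all sufficiently large $i$. Thus we may switch from level $k$ to level $k+1$ at an arbitrarily late time.

Now let $c$ and $K$ belong to $k_0$, and let $|\hat g|_K\leq\delta$ with $\delta$ small. Start at level $k_0$ with the pair $(g,C\delta)$, where the fixed constant $C$ ensures that $\|v\|_{k_0}\leq1$. Pass through all levels $k>k_0$, switching so late that the increments at level $k$ add up to at most $2^{-k}\delta$ in $\cH^k$. Then $\delta^{(i)}\to0$, and $v^{(i)}$ converges in $\V$. The limit $v^{(\infty)}$ lies in $\fh$ by Lemma \ref{lie}(a), and $\|v^{(\infty)}-v\|_{k_0}=O(\delta^{c/2})$. As $k_0>n$, the field $w\coloneqq C\delta v^{(\infty)}$ satisfies $|\hat g-w|_0\leq\delta^{1+c/3}$.
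\end{proof}

\section{Proof of Theorems \ref{main} and \ref{crit}}

It remains to construct submanifold charts. In Lemmas \ref{proj}--\ref{adapt}, we assume condition (b) of Theorem \ref{crit}. Then $H$ has small frames. Choose $e_1,\ldots,e_p\in\fh$ which span each tangent space, and put $A_i\coloneqq[e_i,\cdot\,]$. Then $u\in\cH^k$ lies in $\cH^{k+1}$ if and only if $A_iu\in\cH^k$ for all $i$, and
\begin{equation}\label{ell2}
\|u\|_{k+1}\leq C_k\Big(\|u\|_k+\sum_i\|A_iu\|_k\Big).
\end{equation}

\begin{lemma}\label{proj}
Let $P$ be the orthogonal projection onto the closure of $\fh$ in $\cH^0$, and $Q\coloneqq1-P$. Then $P$ and the commutators $[A_i,P]$ are bounded on each $\cH^k$, $k\geq0$, and $P\V=\fh$.
\end{lemma}

\begin{proof}
Let $U_t\coloneqq(\Fl^{e_i}_t)_*$. Then $QU_tP=0$. By a change of variables, $U_{-t}^*=B_tU_t$ for a smooth family of bundle automorphisms $B_t$ with $B_0=1$. Taking adjoints in $QU_{-t}P=0$ gives $PB_tU_tQ=0$. Hence
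\[U_tP-PU_t=-PU_tQ=P(B_t-1)U_tQ.\]
Differentiating at $t=0$ in the sense of distributions, we get $A_iPu=PA_iu-P\dot B_0Qu$ for $u\in\cH^1$. The boundedness assertions follow by induction from \eqref{ell2}. The operators $S_j$ preserve $\fh$. By Lemma \ref{smooth}(a), they map $P\cH^0$ into $\fh$. Letting $j\to\infty$, we obtain $P\V=\fh$.
\end{proof}

We use the Nash--Moser theorem in the following form \cite[II.3.1.1 and III.1.1.1]{Ham}. Let $\Phi$ be a smooth tame map between open subsets of tame Fr\'echet spaces, such as spaces of smooth sections over compact manifolds with boundary. If each $\Phi'(a)$ is invertible and $(a,y)\mapsto\Phi'(a)^{-1}y$ is continuous and tame, then $\Phi$ is locally invertible, with smooth tame local inverses.

\begin{lemma}\label{chart}
There is a diffeomorphism $\sigma$ from a $0$-neighbourhood in $\V$ onto an $\id$-neighbourhood in $\Diff^\infty(M)$ with $\sigma(0)=\id$ and $\sigma(a)\in H$ for $a\in\fh$. Its left logarithmic derivative at $a$ has the form $1+N(a)$, where, for some $r\in\N$ and all $k\geq1$,
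\begin{equation}\label{N}
\|N(a)b\|_0\leq C\|a\|_r\|b\|_0,\qquad\|N(a)b\|_k\leq C_k\big(\|b\|_{k-1}+\|a\|_{k+r}\|b\|_0\big).
\end{equation}
\end{lemma}

\begin{proof}
For $t\in[0,1]$, put
\[R_t\coloneqq(1-t^4)\big(Pe^{-t^4\Lambda^4}P+Qe^{-t^4\Lambda^4}Q\big).\]
Then $R_0=1$, $R_1=0$ and $R_t\fh\subseteq\fh$. By Lemma \ref{proj},
\begin{equation}\label{R}
\|\partial_t^lR_ta\|_k\leq C\|a\|_{k+l},\qquad\|\partial_tR_ta\|_k\leq Ct^3\|a\|_{k+4},\qquad\|R_tb\|_{k+l}\leq Ct^{-l}\|b\|_k.
\end{equation}
Let $\gamma_t$ solve $(T\gamma_t)^{-1}\partial_t\gamma_t=u_t\coloneqq\partial_tR_ta$ with $\gamma_1=\id$, and put $\sigma(a)\coloneqq\gamma_0$. By Lemma \ref{lie}(b), we have $\sigma(\fh)\subseteq H$.

The path $\gamma$ is a smooth tame function of $u$ near $0$. Indeed, taking the logarithmic derivative is a smooth tame map on paths, and its linearization is inverted by variation of constants. By \eqref{R}, the map $\sigma$ is thus smooth tame.

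If $a$ is varied in the direction $b$, the left trivialized variation $\eta_t$ of $\gamma_t$ satisfies $\partial_t\eta_t=\partial_tR_tb+[u_t,\eta_t]$ and $\eta_1=0$. Solving for $\eta_t-R_tb$, we find that $\eta_0=b+N(a)b$ with
\[N(a)b=\int_0^1(\gamma_0^{-1}\gamma_t)_*[R_tb,u_t]\,dt.\]
For a suitable fixed $r'$ and $a$ near $0$, Leibniz' rule and interpolation give
\begin{align*}
\|(\gamma_0^{-1}\gamma_t)_*w\|_k&\leq C_k\big(\|w\|_k+\|a\|_{k+r'}\|w\|_0\big),\\
\|[w,u]\|_k&\leq C_k\big(\|w\|_{k+1}\|u\|_{r'}+\|w\|_1\|u\|_{k+r'}\big).
\end{align*}
With \eqref{R}, these estimates imply \eqref{N}, because the factor $t^3$ absorbs $t^{-2}$.

For small $\|a\|_r$, the operator $1+N(a)$ is invertible on $\cH^0$. By \eqref{N} and induction, the solution of $(1+N(a))b=y$ satisfies $\|b\|_k\leq C_k(\|y\|_k+\|a\|_{k+r}\|y\|_0)$. The resolvent identity shows that it depends continuously on $(a,y)$. The derivative of $a\mapsto\sigma(a)^\wedge$ is the composition of $1+N(a)$ with a bundle automorphism which depends smoothly on the $1$-jet of $\sigma(a)$. So the Nash--Moser theorem applies.
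\end{proof}

\begin{lemma}\label{adapt}
If $a\in\V$ is close to $0$ and $\sigma(a)\in H$, then $a\in\fh$.
\end{lemma}

\begin{proof}
Otherwise, there are null sequences $a_\nu\in Q\V\setminus\{0\}$ and $b_\nu\in\fh$ such that $g_\nu\coloneqq\sigma(b_\nu)^{-1}\sigma(b_\nu+a_\nu)\in H$. Put $t_\nu\coloneqq\|a_\nu\|_0$. For each $l$, we have $\|a_\nu\|_l^2\leq t_\nu\|a_\nu\|_{2l}=o(t_\nu)$. Taylor's formula therefore gives
\begin{equation}\label{taylor}
\hat g_\nu=a_\nu+N(b_\nu)a_\nu+o(t_\nu)\qquad\text{in each }\cH^k,
\end{equation}
as well as $|\hat g_\nu|_l^2=o(t_\nu)$ for each $l$.

Since $(g_\nu)_*e_i-e_i\in\fh$, \eqref{push} shows that $\|QA_i\hat g_\nu\|_k=o(t_\nu)$. By Lemma \ref{proj} and \eqref{ell2}, we get $\|Q\hat g_\nu\|_{k+1}\leq C_k\|\hat g_\nu\|_k+o(t_\nu)$. Together with \eqref{N} and \eqref{taylor}, this yields $\|a_\nu\|_{k+1}\leq C_k\|a_\nu\|_k$ for all $k$.

Hence $a_\nu/t_\nu$ and $\hat g_\nu/t_\nu$ are bounded in $\V$, and their difference tends to $0$ in $\cH^0$. Along a subsequence, both converge in $\V$ to some $w\in Q\V$ with $\|w\|_0=1$. But $w\in\fh$ by Lemma \ref{lie}(a), a contradiction.
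\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{main} and \ref{crit}]
(a)$\Rightarrow$(b): The values of $\fh$ form an $H$-invariant involutive distribution, which has constant rank. Each element of $H$ near $\id$ is joined to $\id$ by a smooth path in $H$. By Lemma \ref{lie}(b), it moves $x_0$ within its leaf. By \ref{effros}, this leaf has interior points in $M$. So the rank is $n$.

(b)$\Rightarrow$(c): Flows of linear combinations of $e_1,\ldots,e_p$ provide $g\in H$ with $g(x)=y$ and $|\hat g|_k\leq C_kd(x,y)$.

(c)$\Rightarrow$(d): Apply (c) to $x_0$ and the points $\exp_{x_0}(\eps b_i)$, for an orthonormal basis $b_1,\ldots,b_n$ of $T_{x_0}M$.

(d)$\Rightarrow$(b): Let $l$ and $c$ be as in Proposition \ref{approx}, and choose $\theta>0$ with $(1-\theta)(n+c)>n+\theta$. Take $g_1,\ldots,g_n$ as in the definition of small frames, with $k=l$. There are $w_i\in\fh$ with $|\hat g_i-w_i|_0\leq\eps^{(1-\theta)(1+c)}$. The determinants of the $\hat g_i(x_0)$ and of the $w_i(x_0)$ differ by $O(\eps^{(1-\theta)(n+c)})$. For small $\eps$, the latter is therefore non-zero. By transitivity, (b) follows.

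(b)$\Rightarrow$(a): By Lemmas \ref{chart} and \ref{adapt}, a restriction of $\sigma^{-1}$ is a chart around $\id$ adapted to $H$. Its translates show that $H$ is a submanifold modeled on $\fh=P\V$, and hence a Lie group. By Lemma \ref{lie}(b), the smooth evolution map of $\Diff^\infty(M)$ takes curves in $\fh$ into this submanifold. Thus $H$ is regular.

This proves Theorem \ref{crit}. Theorem \ref{main} follows with Proposition \ref{frames}.
\end{proof}

\section{Proof of Theorem \ref{counter}}

We combine Hurwitz's power series with integral derivatives and the shears of $\C^2$ familiar from \cite{RR}.

\begin{lemma}\label{hurwitz}
Let $z_1,\ldots,z_p\in\C\setminus\{0\}$ be distinct and $r\in\C^p$. Then there is an entire function $\varphi(z)=\sum_{m\geq2}a_mz^m/m!$ with $a_m\in\Z[i]$ and $\varphi(z_\nu)=r_\nu$ for all $\nu$.
\end{lemma}

\begin{proof}
Let $V_m$ be the matrix with entries $z_\nu^{m+l}/(m+l)!$ for $1\leq\nu\leq p$ and $0\leq l<p$. It is a fixed Vandermonde matrix multiplied by two diagonal matrices. Hence $\|V_m\|\leq C^m/m!$ and $\|V_m^{-1}\|\leq C^m(m+p)!$.

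For $m=2,2+p,2+2p,\ldots$ in turn, let $(a_m,\ldots,a_{m+p-1})$ be a point of $\Z[i]^p$ nearest to $V_m^{-1}r$, and subtract its image under $V_m$ from $r$. The new remainder has norm at most $C\|V_m\|$, which tends to $0$. The next $p$ coefficients are then bounded by $C\|V_{m+p}^{-1}\|\,\|V_m\|+1$. So $|a_m|$ grows at most exponentially, and $\varphi$ is entire with the required values.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{counter}]
Let $H$ be the set of all holomorphic automorphisms $f$ of $\C^2$ such that $f(0)=0$, $f'(0)=\id$ and $\partial^\alpha f(0)\in\Z[i]^2$ for all multi-indices $\alpha$. The higher chain rule has integer coefficients. Hence $H$ is closed under composition and, by induction on $|\alpha|$, under inversion.

We let $H$ act on $X\coloneqq\C^2\setminus\{0\}$. If $f_\nu\in H$ converge in $\Diff^\infty(X)$, so do their inverses. By the maximum principle, both sequences converge locally uniformly on $\C^2$. Thus $H$ is closed, and the maps $f\mapsto\partial^\alpha f(0)$ are continuous on $H$. They have discrete range and separate points. So $H$ is totally disconnected.

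The group $H$ contains the shears $(z,w)\mapsto(z+\varphi(w),w)$ and $(z,w)\mapsto(z,w+\varphi(z))$ for all $\varphi$ as in Lemma \ref{hurwitz}. Consider $p$ distinct points of $X$. Points with equal $w$-coordinates have distinct $z$-coordinates, and points with $w=0$ have $z\neq0$. Hence a shear of the first kind makes all $z$-coordinates distinct and non-zero. A shear of the second kind then moves the $w$-coordinates to $1,\ldots,p$, and another shear of the first kind moves the points to $(0,1),\ldots,(0,p)$. Thus $H$ is $p$-transitive. Finally, a $2$-transitive group preserves no foliation with leaves of intermediate dimension, as it maps pairs in one leaf to pairs in different leaves.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ban} Banaszczyk, W., ``Additive Subgroups of Topological Vector Spaces'', Lecture Notes in Math.\ \textbf{1466}, Springer, Berlin, 1991.

\bibitem{Ban93} Banaszczyk, W., \emph{New bounds in some transference theorems in the geometry of numbers}, Math.\ Ann.\ \textbf{296} (1993), 625--635.

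\bibitem{BM} Bochner, S. and D. Montgomery, \emph{Locally compact groups of differentiable transformations}, Ann.\ of Math.\ \textbf{47} (1946), 639--653.

\bibitem{EM} Ebin, D. G. and J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann.\ of Math.\ \textbf{92} (1970), 102--163.

\bibitem{Effros} Effros, E. G., \emph{Transformation groups and $C^*$-algebras}, Ann.\ of Math.\ \textbf{81} (1965), 38--55.

\bibitem{Ghys} Ghys, \'E., \emph{Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e}, Bol.\ Soc.\ Brasil.\ Mat.\ \textbf{24} (1993), 137--178.

\bibitem{GM} Giblin, J. and V. Markovic, \emph{Classification of continuously transitive circle groups}, Geom.\ Topol.\ \textbf{10} (2006), 1319--1346.

\bibitem{G06} Gl\"ockner, H., \emph{Fundamental problems in the theory of infinite-dimensional Lie groups}, 2006, arXiv:math/0602078.

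\bibitem{G} Gl\"ockner, H., \emph{Diffeomorphism groups of convex polytopes}, J. Convex Anal.\ \textbf{30} (2023), 343--358.

\bibitem{GN} Gl\"ockner, H. and K.-H. Neeb, ``Infinite-Dimensional Lie Groups'', 2026, arXiv:2602.12362.

\bibitem{Ham} Hamilton, R. S., \emph{The inverse function theorem of Nash and Moser}, Bull.\ Amer.\ Math.\ Soc.\ \textbf{7} (1982), 65--222.

\bibitem{Jakob} Jakob, J., \emph{Diffeomorphism groups of compact locally polyhedral manifolds}, preprint, 2026, arXiv:2606.14423.

\bibitem{Kob} Kobayashi, S., ``Transformation Groups in Differential Geometry'', Springer, Berlin, 1972.

\bibitem{LR} Loray, F. and J. C. Rebelo, \emph{Minimal, rigid foliations by curves on $\mathbb{CP}^n$}, J. Eur.\ Math.\ Soc.\ \textbf{5} (2003), 147--201.

\bibitem{Milnor} Milnor, J., \emph{Remarks on infinite-dimensional Lie groups}, pp.\ 1007--1057 in: B. S. DeWitt and R. Stora (eds.), ``Relativit\'e, groupes et topologie II'', North-Holland, Amsterdam, 1984.

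\bibitem{MZ} Montgomery, D. and L. Zippin, ``Topological Transformation Groups'', Interscience, New York, 1955.

\bibitem{Nakai} Nakai, I., \emph{Separatrices for non solvable dynamics on $\C,0$}, Ann.\ Inst.\ Fourier \textbf{44} (1994), 569--599.

\bibitem{Omori} Omori, H., ``Infinite-Dimensional Lie Groups'', Transl.\ Math.\ Monogr.\ \textbf{158}, AMS, Providence, 1997.

\bibitem{RSS} Repov\v{s}, D., A. B. Skopenkov and E. V. \v{S}\v{c}epin, \emph{$C^1$-homogeneous compacta in $\R^n$ are $C^1$-submanifolds of $\R^n$}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{124} (1996), 1219--1226.

\bibitem{RR} Rosay, J.-P. and W. Rudin, \emph{Holomorphic maps from $\C^n$ to $\C^n$}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{310} (1988), 47--86.

\end{thebibliography}
\end{document}
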